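\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{cons}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ct}{C\tau}
\newcommand{\piss}{\pi_{*,*}}
\newcommand{\Ob}{\overline{O}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Exotic Motivic Periodic Families at Every Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivic homotopy theory over $\C$ has exotic periodicity operators $w_0=\eta,w_1,w_2,\ldots$ at the prime $2$. Periodic families in the motivic stable stems were known for $w_0$ and $w_1$. We prove that for every $n$ there are infinite $w_n$-periodic families all of whose members are non-zero. We also determine, up to polynomial factors, the size of the motivic stable stems in every sector whose edge lies between the slopes of $w_n$ and $w_{n+1}$: through weight $K$, their total length is the $n$th power of the binary partition function of $K$. In an explicit range of sectors, $w_n$-periodic families account for all but a vanishing fraction of this length.
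\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Chromatic homotopy theory produces infinite families in the stable stems from a finite complex $Y$ with a non-nilpotent self-map $y$. Suppressing suspensions, the members of a family are the composites
\begin{equation}\label{eq:family}
S\xrightarrow{\ \xi\ }Y\xrightarrow{\ y^k\ }Y\xrightarrow{\ p\ }S,\qquad k\geq 0.
\end{equation}
Periodicity theorems supply $Y$ and $y$. They do not say whether these composites are essential, since $p$ might annihilate every periodic class.

From now on $S$ is the $2$-completed motivic sphere over $\C$. Besides the usual operators $v_n$, there is a second sequence starting with the non-nilpotent Hopf map $w_0=\eta$. Andrews and Miller \cite{AM} computed the $\eta$-periodic stems. Andrews \cite{And} constructed a $w_1^4$-self-map and used it to find infinite families. Further $w_1$-periodic structure appears in \cite{IKLRZ} and \cite{Mor2}. For every $n$, Gheorghe \cite{Ghe} constructed a motivic field $K(w_n)$ with coefficients $\F_2[w_n^{\pm1}]$, where $w_n$ has stem $2^{n+2}-3$ and weight $2^{n+1}-1$. Krause \cite{Kra} then constructed self-maps for all the $w_n$, as part of a larger doubly indexed collection of periodicities. See \cite{Mor1} for a survey.

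Self-maps and detecting theories are thus available at every exotic height. For $n\geq 2$, however, we know of no earlier proof that the sphere contains an infinite $w_n$-periodic family. Call a self-map $y$ of a finite cellular spectrum $Y$ a \emph{$w_n$-self-map} if $K(w_m)_{*,*}Y=0$ for $m<n$, if $K(w_n)_{*,*}Y\neq0$, and if $y$ acts on the latter as a positive power of $w_n$.

\begin{thm}\label{thm:exist}
For every $n\geq1$ there are a finite cellular spectrum $Y$, a $w_n$-self-map $y$, and maps $\xi$ and $p$ such that all the composites \eqref{eq:family} are non-zero.
\end{thm}

We find these families by measuring the motivic stable stems. The \emph{Adams--Novikov filtration} of $\pi_{s,w}$ is $f=2w-s$, and we call $w/f$ the \emph{slope}. Thus $w_n$ has slope $2^{n+1}-1$. Up to bounded shifts, the stems are classical for $f\leq0$, vanish in slopes less than $1$, and are $\eta$-periodic in slopes less than $3$. The slopes beyond $3$ form the region that Gheorghe and Isaksen \cite{GI} single out as not understood. For a bigraded group $M$ and $D>1$, put
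\[
\ell_D(M;K)=\sum_{0<w\leq K,\ \ w\leq D(2w-s)}\log_2|M_{s,w}|.
\]
Let $b(K)$ be the number of partitions of integers $\leq K$ into powers of $2$. By Mahler \cite{Mah}, $\log_2 b(K)\sim\frac12(\log_2K)^2$, so $b$ grows faster than any polynomial.

\begin{thm}\label{thm:size}
Let $n\geq0$ and $2^{n+1}-1<D<2^{n+2}-1$. There is a constant $C$ such that, for all large $K$,
\[
K^{-C}\,b(K)^n\ \leq\ \ell_D(\piss S;K)\ \leq\ K^{C}\,b(K)^n .
\]
The same holds for $\piss \Ct$, which is the classical Adams--Novikov $E_2$-page.
\end{thm}

The exponent of $b(K)$ therefore increases by one at the slope of each $w_n$ with $n\geq1$, and nowhere else. In particular these slopes can be read off from the orders of the groups $\pi_{s,w}S$, and Krause's additional periodicities cause no jump. The next result explains the jumps. Together with Theorem \ref{thm:size} it implies Theorem \ref{thm:exist}.

\begin{thm}\label{thm:most}
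Let $n\geq1$, let $2^{n+1}-1<D<2^{n+2}-2$, and let $A>0$. There are a finite cellular spectrum $Y$ with a $w_n$-self-map $y$, a map $p\colon Y\to S$ with image $M\subseteq\piss S$, and a bigraded subgroup $N\subseteq M$, such that
\begin{enumerate}
\item if $\xi\in\pi_{s,w}Y$ and $p\xi\notin N$, then $py^k\xi\neq0$ for all $k\geq0$;
\item $\ell_D(N;K)+\ell_D(\piss S/M;K)=O\big(K^{-A}\,\ell_D(\piss S;K)\big)$.
\end{enumerate}
\end{thm}

The main work in Theorem \ref{thm:size} is the upper bound. We pass from the sphere to a ring with polynomial homotopy by coning off infinitely many classes. Near a vanishing line, all but finitely many of them are nilpotent with a uniform exponent, and this keeps the loss polynomial. For Theorem \ref{thm:most}, we build the sphere from a complex with a $w_n$-self-map and two complexes whose homotopy is much smaller than that of the sphere. The essential one is a Frobenius twist of a summand of a smash power of a quaternionic projective space.

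We work only at the prime $2$. The method does not identify individual families or give explicit periods.

\subsection{Organization}\mbox{}

\medskip
\noindent\textbf{Section \ref{sec:prelim}.} We introduce the $\Ct$-algebras used in the paper, prove relations in their homotopy, and review vanishing lines and self-maps.

\medskip
\noindent\textbf{Section \ref{sec:size}.} We bound the homotopy of a finite complex along a vanishing line, and deduce Theorem \ref{thm:size}.

\medskip
\noindent\textbf{Section \ref{sec:families}.} We construct the complexes with small homotopy and prove Theorem \ref{thm:most}.

\subsection{Acknowledgment}

Several ideas are borrowed. Burklund \cite{Bur} showed that the total rank of the first $K$ motivic stems is $\exp(\Theta(\log^3K))$, and our lower bound adapts his method of counting cells to a sector. Proposition \ref{prop:selfmap} is a form of Krause's theorem, which builds on \cite{HS} and \cite{Pal01}. Parts (1) and (3) of Lemma \ref{lem:rel} are relations of the kind used by Wilkerson \cite{Wil} and Palmieri \cite{Pal01}, and part (2) extends the key differential of \cite{AM}. Lemma \ref{lem:adjoin} and its use follow Palmieri's proof of the nilpotence theorem for the Steenrod algebra, itself modelled on \cite{DHS}. In the cohomology of the Steenrod algebra, periodic families can be obtained from \cite{Pal99}, and the exponent $n$ in Theorem \ref{thm:size} is suggested by the localized computations of \cite{DM} and \cite{MRS}.

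\section{$\Ct$-Algebras and Vanishing Lines}\label{sec:prelim}

We fix notation in \ref{ss:setting}. In \ref{ss:algebras} we describe a chain of algebras leading from the sphere to an algebra with polynomial homotopy. In \ref{ss:lines} we construct self-maps parallel to vanishing lines, and in \ref{ss:smith} we recall a construction of J.~H.~Smith.

\subsection{Cellular motivic spectra and comodules}\label{ss:setting}

We work with cellular modules over $S$. The spheres are compact generators, and \emph{finite} means compact. Thick subcategories are understood to be closed under all bigraded suspensions. A thick subcategory of finite objects is then closed under the dual $(-)^\vee$ and under smashing with finite objects. An object is \emph{torsion} if its identity is killed by a power of $2$. We use the following standard facts \cite{GI,GWX,Pst}.

\begin{itemize}
\item The group $\pi_{s,w}S$ is finitely generated over $\Z_2$, finite if $s\neq0$, and zero if $s<w$.
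\item Betti realization identifies the objects on which $\tau\in\pi_{0,-1}S$ is invertible with modules over the classical $2$-complete sphere.
\item The category of $\Ct$-modules is symmetric monoidally equivalent to Hovey's stable category of even comodules over the $2$-completed Hopf algebroid $(BP_*,\Gamma)$, where $\Gamma=BP_*BP$. Under this equivalence $\Ct\wedge\mathbb P^N$ corresponds to $\widetilde{BP}_*\C P^N$.
\end{itemize}

We regard comodules as motivic spectra, so $BP_*=\Ct$ and
\[
\pi_{s,w}M=\Ext_\Gamma^{2w-s,\,2w}(BP_*,M).
\]
Short exact sequences become cofiber sequences, filtered colimits are preserved, and commutative comodule algebras become $E_\infty$ rings.

\begin{nota}
We write $[f,w]$ for the bidegree with filtration $f$ and weight $w$, so $\pi_{[f,w]}=\pi_{2w-f,w}$. Thus $|\tau|=[-2,-1]$ and $|v_i|=[0,2^i-1]$, and the simplicial suspension $\Sigma$ has degree $[-1,0]$. The cofiber of a self-map $z$ of $Z$ is $Z/z$. There are short exact sequences
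\begin{equation}\label{eq:les}
0\to(\operatorname{coker} z)_\alpha\to\pi_\alpha(Z/z)\to(\ker z)_{\alpha-|z|+[1,0]}\to0 .
\end{equation}
An infinite iterated cofiber $Z/(z_1,z_2,\ldots)$ is the colimit of the finite ones.
\end{nota}

\subsection{Some comodule algebras}\label{ss:algebras}

For $1\leq m\leq\infty$ let $I_m=(2,v_1,\ldots,v_{m-1})$, and let $I=I_\infty$. The Hopf algebra $P=\Gamma/I=\F_2[t_1,t_2,\ldots]$, graded by weight, is the classical dual Steenrod algebra. We have $\piss P=\F_2$. From \cite[Section 4.3]{Rav86} we recall that
\begin{align}
\Delta t_i&\equiv\textstyle\sum_{c=0}^i t_c\otimes t_{i-c}^{2^c} &&\bmod I_m,\quad\text{for } i\leq m,\label{eq:coprod}\\
\eta_Rv_{m+a}&\equiv v_{m+a}+v_mt_a^{2^m}+v_m^{2^a}t_a&&\bmod (I_m,t_1,\ldots,t_{a-1}).\label{eq:unit}
\end{align}

\begin{nota}\label{nota:alg}
For $1\leq a\leq m$ and $0\leq k\leq\infty$, consider the subcomodule algebra
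\[
T_m(a,k)=(BP_*/I_m)[t_1,\ldots,t_{a-1},t_a^{2^k}]\subseteq\Gamma/I_m ,
\]
where the last generator is omitted if $k=\infty$. We drop the index $m$ when it is $\infty$. Note that $T_m(1,\infty)=BP_*/I_m$ and $T_m(a,0)=T_m(a+1,\infty)$.

Given a pair $(a,j)$ with $0\leq j<a$, put
\[
U_i=T(a,j+1)[t_{a+1}^{2^a},\ldots,t_{i-1}^{2^a}]\quad(i>a),\qquad U=\bigcup_iU_i .
\]
These are sub-Hopf algebras of $P$, and $U_{a+1}=T(a,j+1)$.
\end{nota}

By change of rings \cite[A1.3.12]{Rav86}, the homotopy of each of these algebras is the cohomology of the quotient of $\Gamma/I_m$ by the listed generators. When $t_i^{2^k}$ is primitive in that quotient, it defines a class $h_{i,k}$ of degree $[1,d_{i,k}]$, where
\[
d_{i,k}=2^k(2^i-1).
\]
Distinct pairs $(i,k)$ give distinct integers $d_{i,k}$. In the quotient belonging to $U$ every $t_i$ is primitive, so its dual is an exterior algebra and
\begin{equation}\label{eq:piU}
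\piss U=\F_2[h_{a,0},\ldots,h_{a,j}]\,[\,h_{i,k}: i>a,\ 0\leq k<a\,].
\end{equation}

Suppose that $O$ is one of these algebras and that the reduced coproduct of $u=t_i^{2^k}$ lies in $O\otimes O$. Then the subcomodule $O\{1,u\}$ is the $O$-module $O/h_{i,k}$. A polynomial algebra $O[u]$ is the tensor product over $O$ of the modules $O\{1,u^{2^c}\}$. Hence, for finite $k$,
\begin{equation}\label{eq:cones}
\begin{aligned}
T_m(a,k)&=T_m(a,k+1)/h_{a,k}=T_m(a,\infty)/(h_{a,k},h_{a,k+1},\ldots),\\
U_{i+1}&=U_i/(h_{i,a},h_{i,a+1},\ldots).
\end{aligned}
\end{equation}
Also $T_{m+1}(a,k)=T_m(a,k)/v_m$. The point of the next lemma is that its exponents depend only on $a$ and $j$.

\begin{lemma}\label{lem:rel}
Let $m\geq2a$. In (2) and (3), let $0\leq j<a$ and $x=h_{a,j}$.
\begin{enumerate}
\item In $\piss T_m(a,\infty)$ we have $h_{a,k}^{2^a+2}=0$ for all $k\geq a$.
\item In $\piss T_m(a,j+1)$, with $m$ finite, we have $x\,v_m^{2^{a+j}}=0$.
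\item In $x^{-1}\piss U_i$ we have $h_{i,k}^{2^j}=0$ for $a\leq k<a+j$, and $h_{i,k}=0$ for $k\geq a+j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cohomology of a commutative Hopf algebra over $\F_2$ has Steenrod operations \cite{May}. The operation $Sq^0$ is a ring map, and $Sq^0h_{i,k}=h_{i,k+1}$. For a class $u$ of filtration $1$ write $u_{(c)}=(Sq^0)^cu$. If $u,v$ have filtration $1$ and $uv=0$, then applying $Sq^1,Sq^2,Sq^4,\ldots$ in turn and using the Cartan formula gives
\begin{equation}\label{eq:serre}
u^{2^c}v_{(c)}=u_{(c)}v^{2^c}\qquad(c\geq1).
\end{equation}

(1) By \eqref{eq:coprod} it suffices to work in the cohomology of the Hopf algebra $\F_2[t_a,\ldots,t_{2a}]$. There the coboundary of $t_{2a}$ gives $h_{a,0}h_{a,a}=0$. Equation \eqref{eq:serre} with $c=a$ reads $h_{a,0}^{2^a}h_{a,2a}=h_{a,a}^{2^a+1}$. Multiply by $h_{a,a}$ and apply powers of $Sq^0$.

(2) In the relevant quotient $t_a^{2^m}=0$. By \eqref{eq:unit}, the coboundary of $v_{m+a}^{2^j}$ is $v_m^{2^{a+j}}t_a^{2^j}$.

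(3) In the quotient belonging to $U_i$, the reduced coproduct of $t_{a+i}$ is $t_a\otimes t_i^{2^a}$. So $h_{a,l}h_{i,a+l}=0$ for $0\leq l\leq j$, and in particular $xh_{i,a+j}=0$. Since $Sq^0x=0$, equation \eqref{eq:serre} gives $x^{2^c}h_{i,a+j+c}=0$ for all $c$. For $l<j$ and $c=j-l$, it gives $x\,h_{i,a+l}^{2^c}=h_{a,l}^{2^c}h_{i,a+j}$, which is killed by $x$.
\end{proof}

\subsection{Vanishing lines and self-maps}\label{ss:lines}

\begin{defn}
For $d\geq1$ put $\delta_d[f,w]=w-df$. An object $Z$ \emph{has a $d$-line} if there is a constant $C$ such that $\pi_\alpha Z=0$ whenever $\delta_d(\alpha)<-C$. An object is \emph{$d$-connective} if it is built by colimits and extensions from spheres whose degrees satisfy $\delta_d\geq0$.
\end{defn}

The finite objects with a $d$-line form a thick subcategory. Since $\delta_1=s-w$, every finite object has a $1$-line. Suspension raises $\delta_d$ by $d$, so smashing with a $d$-connective object preserves a $d$-line together with its constant $C$. The algebras of Notation \ref{nota:alg}, and all $P$-comodules in non-negative weights, are $d$-connective for every $d$.

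Let $A(r)$ be the subalgebra of the classical Steenrod algebra generated by $Sq^1,\ldots,Sq^{2^r}$. Put $O_r=P\,\square_{A(r)_*}\F_2$, so that $\piss O_r=\Ext_{A(r)}(\F_2,\F_2)$. This ring is a finite module over a subring generated by classes $\zeta_{i,k}$, for $i+k\leq r+1$, where the degree of $\zeta_{i,k}$ is a positive multiple of $[1,d_{i,k}]$. This comes from Wilkerson's proof of finite generation \cite{Wil}: the algebra $A(r)$ is an iterated central extension by exterior algebras on classes of degrees $d_{i,k}$, and at each stage a power of the fiber generator survives.

\begin{lemma}\label{lem:descent}
Let $1\leq d<2^{r+1}$ be an integer, let $\Ob$ be the fiber of $S\to O_r$, and let $Z$ be finite and torsion. Then $\Ob$ is $d$-connective, and the following hold.
\begin{enumerate}
\item Suppose that $Z$ has a $d$-line. For every $c$ there is a $k$ such that, for all $d$-connective $W$, the map $\Ob^{\wedge k}\wedge W\wedge Z\to W\wedge Z$ is zero on homotopy in degrees with $\delta_d\leq c$.
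\item If $O_r\wedge Z$ has a $d$-line, then so does $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Factor the unit as $S\to S/2\to BP_*/2\to BP_*/I\to O_r$. The fibers of the last three maps are built from spheres with $\delta_d\geq1$. Indeed $\delta_d(\tau)=2d-1$ and $\delta_d(v_i)=2^i-1$, and the positive weights of $O_r$ are at least $2^{r+1}$. So $\Ob$ consists of a bottom cell, which maps to $S$ by $2$, and of cells with $\delta_d\geq1$.

If $2^e$ kills $Z$, then $\Ob^{\wedge e}\wedge Z\to Z$ factors through $(\Ob^{\wedge e}/S)\wedge Z$. Hence the map in (1) with $k=el$ factors through $(\Ob^{\wedge e}/S)^{\wedge l}\wedge W\wedge Z$, whose homotopy vanishes for $\delta_d<l-C$. This proves (1).

In (2), all the objects $O_r\wedge\Ob^{\wedge k}\wedge Z$ have the same $d$-line. A class in $\piss Z$ beyond that line lifts to every $\Ob^{\wedge k}\wedge Z$. It is zero by (1), applied to the $1$-line of $Z$.
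\end{proof}

Let $\mathcal D=\{d_{i,k}:i\geq1,\ k\geq0\}$. For $d\in\mathcal D$ let $d^+$ be the next element of $\mathcal D$.

\begin{prop}[cf.\ \cite{Kra}]\label{prop:selfmap}
Let $Y$ be finite and torsion, with a $d$-line for some $d\in\mathcal D$. Then $Y$ has a self-map $y$ of degree $[f,df]$, with $f>0$, such that $Y/y$ has a $d^+$-line.
\end{prop}

\begin{proof}
Choose $r$ with $2^{r+1}>d^+$. Put $O=O_r$ and $Z=Y\wedge Y^\vee$, and let $\zeta$ be the class $\zeta_{i,k}$ with $d_{i,k}=d$. Consider the multiplicative $O$-based Adams spectral sequence of the ring $Z$.

The difference $\epsilon\in\piss(O\wedge O)$ of the two images of $\zeta$ comes from the fiber of the multiplication, which is $O\wedge\Sigma\Ob$ as a left $O$-module. So the image of $\epsilon^l$ in $\piss(O\wedge O\wedge Z)$ comes from a class of $O\wedge(\Sigma\Ob)^{\wedge l}\wedge Z$ with $\delta_d=0$. Such classes vanish for large $l$. Since $\piss(O\wedge O)$ is a commutative $\F_2$-algebra, some $\zeta^{2^l}$ is therefore a cycle on the $E_1$-page. It is central, so by the Leibniz rule a further power survives to any prescribed page.

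The boundary of such a power in $\piss(\Ob\wedge Z)$ has $\delta_d=-d$, whatever the exponent. By Lemma \ref{lem:descent}(1) with $W=\Ob$, this boundary vanishes once the page is late enough. Thus a power of $\zeta$ lifts to an element $y\in\piss Z$.

The module $\piss(O\wedge Y/y)$ is finitely generated over the ring generated by the $\zeta_{i,k}$. Those of slope less than $d$ act nilpotently because of the $d$-line, and $\zeta$ acts nilpotently by construction. The others have slope at least $d^+$. So $O\wedge Y/y$ has a $d^+$-line, and Lemma \ref{lem:descent}(2) applies.
\end{proof}

\begin{cons}[A tower of finite complexes]\label{cons:tower}
Put $Z_1=S/2$. Given $Z_d$, choose a self-map $y_d$ as in Proposition \ref{prop:selfmap} and put $Z_{d^+}=Z_d/y_d$. This defines a finite torsion spectrum $Z_d$ with a $d$-line for each $d\in\mathcal D$. We fix these choices.
\end{cons}

\subsection{Smith's complexes}\label{ss:smith}

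We use the following theorem of J.~H.~Smith; see \cite[Appendix C]{Rav92}. For each $r$ there are integers $N,k$ and an idempotent $e\in\Z_{(2)}[\Sigma_k]$ such that
\[
M_r=e\,\widetilde H_*(\mathbb RP^N;\F_2)^{\otimes k}
\]
is non-zero and free over $A(r)$. We regard $M_r$ as a $P$-comodule, and let $F_r=e\,(\mathbb P^N)^{\wedge k}$ be the corresponding finite motivic spectrum.

\begin{lemma}\label{lem:F}
The spectrum $F_r$ has a $d$-line for every integer $1\leq d<2^{r+1}$. Its Betti realization is rationally non-trivial, and a power of $2$ factors as $S\to F_r\wedge F_r^\vee\to S$.
\end{lemma}

\begin{proof}
We have $BP_*/I\wedge F_r=M_r$, so $\piss(O_r\wedge F_r)$ is finite. By Lemma \ref{lem:descent}(2), $F_r/2$ has a $d$-line, and by Nakayama's lemma so does $F_r$. The realization is non-zero and has only even cells, so its Euler characteristic is a positive integer.
\end{proof}

\section{The Size of the Motivic Stable Stems}\label{sec:size}

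In \ref{ss:band} we count the homotopy of a finite complex far out along a vanishing line. In \ref{ss:sector} we assemble these counts along the tower of Construction \ref{cons:tower} and prove Theorem \ref{thm:size}.

\subsection{Counting along a vanishing line}\label{ss:band}

\begin{remark}[Counting monomials]\label{rem:count}
Deleting the parts equal to $1$ and halving the others shows that $b(2K)\leq(2K+1)b(K)$. Hence $b(cK)=b(K)K^{O(1)}$ for fixed $c>0$. Call a sequence of generators of positive degree \emph{dyadic} if the degree of the $i$th lies between two constant multiples of $2^i$. It follows that a polynomial algebra on $a$ dyadic sequences has $b(K)^aK^{O(1)}$ monomials of degree at most $K$.

If $r$ of the generators are omitted, the count becomes $O(K^{C-r}b(K)^a)$ with $C$ independent of $r$. Indeed, there are on the order of $K^r$ monomials of degree at most $K$ in the omitted generators, and multiplying by them gives distinct monomials of degree at most $2K$.
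\end{remark}

Fix $d=d_{a,j}\in\mathcal D$ in this subsection, and write $\delta=\delta_d$. For an object $Z$ with a $d$-line, define a Laurent series with coefficients in $\mathbb N\cup\{\infty\}$ by
\[
H(Z)=H_d(Z)=\sum_c\Big(\limsup_{f\to\infty}\ \length\pi_{[f,\,df+c]}Z\Big)\,q^c .
\]
Series are compared coefficientwise, and $|H|_K$ is the sum of the coefficients of $q^c$ for $c\leq K$. A series $u$ with coefficients in $\mathbb N$ is \emph{tame} if $|u|_K$ is bounded by a polynomial in $K$. Finite products of tame series are tame.

\begin{lemma}\label{lem:cone}
Let $Z$ have a $d$-line and let $z$ be a self-map of $Z$. Then $H(Z)\leq u_z\,H(Z/z)$, where
\[
u_z=\begin{cases}
1/(1-q^{\delta(z)})&\text{if }\delta(z)>0,\\
q^{-\delta(z)-d}/(1-q^{-\delta(z)})&\text{if }\delta(z)<0,\\
1+q^{\delta(z)}+\cdots+q^{(e-1)\delta(z)}&\text{if }z^e\text{ acts as zero on }\piss Z.
\end{cases}
\]
\end{lemma}

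\begin{proof}
In the first and third cases, filter $\piss Z$ by the images of the powers of $z$. The layers are quotients of shifts of $\operatorname{coker}z$. In the second case, filter by the kernels of the powers of $z$. The $i$th layer embeds in $\ker z$ by means of $z^i$. In each degree these filtrations are finite and exhaustive, with a number of steps bounded in terms of $\delta$. Now apply \eqref{eq:les}.
\end{proof}

\begin{remark}[Infinitely many cones]\label{rem:infinite}
All classes $z$ that we cone off satisfy $\delta(z)+d\geq0$, so the constant of the $d$-line never changes. In each infinite sequence $\delta(z_i)\to\infty$, so any given coefficient of $H$ stabilizes at a finite stage. Lemma \ref{lem:cone} therefore gives
\[
H(Z)\leq\Big(\prod_iu_{z_i}\Big)\,H\big(Z/(z_1,z_2,\ldots)\big).
\]
Suppose that $z_i^e=0$ for a fixed $e$, and that only $O(\log K)$ of the $z_i$ have $\delta(z_i)\leq K$. Then the product is tame, because its coefficients through $q^K$ add up to at most $e^{O(\log K)}$.
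\end{remark}

\begin{prop}\label{prop:band}
Let $Y$ be finite and torsion, with a $d_{a,j}$-line. If $j\geq a$ then $H(Y)=0$. If $j<a$, let $U$ be the algebra attached to $(a,j)$. Then
\begin{align}
|H(Y)|_K&=O\big(K^C\,b(K)^{-1}\,|H(U\wedge Y)|_{3K}\big),\label{eq:bandU}\\
|H(Y)|_K&=O\big(K^C\,b(K)^{a-1}\big),\label{eq:band}
\end{align}
where the exponent $C$ depends only on $a$ and $j$.
\end{prop}

\begin{proof}
Put $m=2a$. Among $\tau$, the $v_i$ and the $h_{i,k}$, only $v_0=2$ and $x=h_{a,j}$ have $\delta=0$. We use \eqref{eq:cones}, Lemma \ref{lem:cone} and Remark \ref{rem:infinite} throughout.

\emph{Step 1.} Let $j'=\min(j,a)$. The algebra $P$ is obtained from $T_m(a,j')$ by coning off the $h_{a,k}$ with $k<j'$, then $v_m,v_{m+1},\ldots$, and then, for $i=a+1,a+2,\ldots$ in turn, the classes $h_{i,0},h_{i,1},\ldots$. None of these has $\delta=0$, and only finitely many have $\delta$ below a given bound. Since $\piss(P\wedge Y)$ is finite, we have $H(P\wedge Y)=0$. Hence
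\begin{equation}\label{eq:step1}
H\big(T_m(a,j')\wedge Y\big)=0 .
\end{equation}

\emph{Step 2.} Cone off $\tau,2,v_1,\ldots,v_{m-1}$ to pass from $Y$ to $T_m(1,\infty)\wedge Y$. The class $2$ is nilpotent on $Y$ and contributes a constant factor. For $i\leq a$, the passage from $T_m(i,\infty)$ to $T_m(i,i)$ contributes a tame factor by Lemma \ref{lem:rel}(1). For $i<a$, the passage from $T_m(i,i)$ to $T_m(i,0)=T_m(i+1,\infty)$ consists of finitely many cones with $\delta\neq0$. Thus $H(Y)$ is at most a tame series times $H(T_m(a,a)\wedge Y)$. If $j\geq a$, this is zero by \eqref{eq:step1}.

Assume from now on that $j<a$. Finitely many further cones with $\delta>0$ lead to $T_m(a,j+1)\wedge Y$.

\emph{Step 3.} The cofiber of $x$ on $T_m(a,j+1)\wedge Y$ has $H=0$ by \eqref{eq:step1}. So for each value of $\delta$, multiplication by $x$ is bijective in large filtration, and inverting $x$ does not change $H$. Having inverted $x$, cone off $v_m,v_{m+1},\ldots$. This contributes a tame factor by Lemma \ref{lem:rel}(2). We obtain a tame series $u$ with
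\[
H(Y)\leq u\,H(x^{-1}U_{a+1}\wedge Y).
\]

\emph{Step 4.} For $i>a$ put $W_i=(x^{-1}U_i\wedge Y)/(h_{i,a},\ldots,h_{i,a+j-1})$. By Lemma \ref{lem:rel}(3) we have $H(x^{-1}U_i\wedge Y)\leq u_iH(W_i)$ for polynomials $u_i$ whose product over all $i$ is tame. By the same lemma the remaining classes $h_{i,k}$ are zero, so their cones split. For modules on which $x$ is invertible, the length in the definition of $H$ does not depend on $f$, so $H$ is additive. Therefore
\[
H(x^{-1}U_{i+1}\wedge Y)=H(W_i)\prod_{k\geq a+j}(1+q^{d_{i,k}})=\frac{H(W_i)}{1-q^{d_{i,a+j}}}.
\]
Combining these relations for all $i$, and using $H(x^{-1}U\wedge Y)\leq H(U\wedge Y)$, we find
\[
H(Y)\cdot V\leq u'\,H(U\wedge Y),\qquad V=\prod_{i>a}\frac1{1-q^{d_{i,a+j}}}.
\]
Here $u'$ is tame, and up to a constant factor it depends only on $(a,j)$. Now $|H(Y)|_K|V|_K\leq|H(Y)V|_{2K}$, and $|V|_K=b(K)K^{O(1)}$ by Remark \ref{rem:count}. This proves \eqref{eq:bandU}.

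\emph{Step 5.} The polynomial ring \eqref{eq:piU} is coherent, so $\piss(U\wedge Y)$ is a finitely generated module over it. The finitely many generators with $\delta<0$ act nilpotently because of the $d$-line. The generators with $\delta>0$, graded by $\delta$, form $a$ dyadic sequences. Hence $|H(U\wedge Y)|_K=O(K^Cb(K)^a)$, and \eqref{eq:band} follows.
\end{proof}

\subsection{Counting in a sector}\label{ss:sector}

\begin{defn}
Fix $D>1$. A bigraded group is \emph{$D$-bounded by} a function $\varphi(K)$ if the following holds for every constant $c$. After discarding finitely many degrees, its total length in the degrees with $w\leq K+c$ and $\delta_D\leq c$ is $O(\varphi(K))$. We apply the same term to a spectrum through its homotopy groups.
\end{defn}

The finite spectra that are $D$-bounded by $\varphi$ form a thick subcategory. For a finite spectrum, the $1$-line implies that the relevant degrees satisfy $-O(1)\leq f,w\leq K+O(1)$. If the spectrum has a $d$-line with $d>D$, only finitely many of these degrees are occupied as $K\to\infty$.

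\begin{lemma}\label{lem:sector}
Let $d\in\mathcal D$ with $d\leq D$, and let $Y$ be finite and torsion with a $d$-line. Let $y$ be a self-map of slope $d$ and positive filtration such that $Y/y$ has a $d^+$-line. Let $L\subseteq\piss Y$ be the $y$-power torsion.
\begin{enumerate}
\item The quotient $\piss Y/L$ is $D$-bounded by $K\,|H_d(Y)|_{2K}$.
\item If $Y/y$ is $D$-bounded by $K^Cb(K)^e$, with $C$ real and $e\geq0$, then $L$ is $D$-bounded by $K^{C+C'}b(K)^e$, where $C'$ depends only on $d$ and $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Multiplication by $y$ is injective on the quotient and preserves $\delta_d$. So the length in a degree with $\delta_d=c$ is at most the coefficient of $q^c$ in $H_d(Y)$. The degrees in question have $c\leq K+O(1)$, and each $c$ occurs $O(K)$ times.

(2) The map $y^i$ embeds $\ker y^{i+1}/\ker y^i$ in $\ker y$, which by \eqref{eq:les} is a quotient of a shift of $\piss(Y/y)$. This map does not increase $\delta_D$, since $d\leq D$. If $y$ has filtration $f$, then $y^i$ lowers $\delta_{d^+}$ by at least $if$ and raises the weight by $dif$. Because $Y/y$ has a $d^+$-line, only indices with $if\leq K+O(1)$ contribute. So there are $O(K)$ layers, each bounded by the length of $\piss(Y/y)$ in degrees with $w\leq(d+1)K+O(1)$ and $\delta_D\leq O(1)$. Now use Remark \ref{rem:count}.
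\end{proof}

\begin{prop}\label{prop:sector}
Let $Y$ be finite and torsion with a $d$-line, where $d\in\mathcal D$, and let $e\geq0$. Suppose that $a\leq e+1$ whenever $j<a$ and $d\leq d_{a,j}\leq D$. Then $Y$ is $D$-bounded by $K^Cb(K)^e$ for some $C$.
\end{prop}

\begin{proof}
This is clear for $d>D$. Otherwise choose $y$ by Proposition \ref{prop:selfmap}. By downward induction on $d$, the claim holds for $Y/y$. Apply Lemma \ref{lem:sector} and Proposition \ref{prop:band}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:size}]
If $d_{a,j}\leq D<2^{n+2}-1$, then $a\leq n+1$. By Proposition \ref{prop:sector}, $S/2$ is $D$-bounded by $K^Cb(K)^n$. By Lemma \ref{lem:F} with $r$ large, a fixed power of $2$ kills $\piss S$ in all but finitely many degrees with $\delta_D\leq0$. Since $(\piss S)/2$ embeds in $\piss(S/2)$, this proves the upper bound for $S$.

For the lower bound, let $U$ be attached to $(a,j)=(n+1,0)$. Put $d=2^{n+1}-1$ and $x=h_{n+1,0}$, and abbreviate $\ell_D(\piss Z;K)$ to $\ell(Z)$. Since $d<D$, there is an $\varepsilon>0$ such that $x^{\lfloor K/2d\rfloor}\mu$ is counted by $\ell(U)$ for all large $K$ and all monomials $\mu$ of weight at most $\varepsilon K$. By \eqref{eq:piU} and Remark \ref{rem:count},
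\[
\ell(U)\geq K^{-C}b(K)^{n+1}.
\]
The comodule $U$ is filtered by copies of $BP_*/I$ shifted by degrees $[0,w']$, one for each monomial of $U$. There are at most $K^Cb(K)$ of them with $w'\leq K$. Lowering the weight of a degree in the sector either stays in the sector or reaches a degree with $w\leq0<f$, where the groups vanish. So
\[
\ell(U)\leq K^Cb(K)\,\ell(BP_*/I).
\]
In the same way \eqref{eq:les} gives $\ell(BP_*/I_{m+1})\leq2\,\ell(BP_*/I_m)$ for $m\geq0$, where $I_0=0$. Only the $v_m$ of weight at most $K$ matter, so $\ell(BP_*/I)=O(K\,\ell(\Ct))$. Finally $\ell(\Ct)\leq2\,\ell_D(\piss S;K+1)$, again by \eqref{eq:les}. These inequalities prove the lower bound for $\Ct$ and for $S$, and the last of them gives the upper bound for $\Ct$.
\end{proof}

\section{The $w_n$-Periodic Families}\label{sec:families}

In this section we fix $n\geq1$, put $d=2^{n+1}-1$, and fix $D$ with $d<D<2d$. Among the slopes $d_{a,j}\leq D$, all except $d=d_{n+1,0}$ have $a\leq n$. In \ref{ss:small} we construct finite spectra $X_r$ with little homotopy in the sector. In \ref{ss:generate} we show that $X_r$, $F_r$ and $Z_d$ together generate the sphere. Theorem \ref{thm:most} follows in \ref{ss:proof}.

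\subsection{A complex with small homotopy}\label{ss:small}

\begin{cons}[The comodule $X_r$]
Let $M$ be a comodule that is finite free over $BP_*/2$ or over $BP_*/I$. Its Frobenius twist $\Phi M$ is obtained by doubling the degrees of a basis and squaring the entries of the coaction matrix. With $N$, $k$ and $e$ as in \ref{ss:smith}, put
\[
X_r=\Phi^{n-1}\Big(e\,\big(\widetilde{BP}_*\mathbb HP^N/2\big)^{\otimes k}\Big).
\]
This is a finite extension of shifts of $BP_*/2$, so it is a finite motivic spectrum, and it is killed by $2$. The cohomology of $\mathbb HP^N$ is that of $\mathbb RP^N$ doubled twice, and one doubling is absorbed by the grading by weight. Hence
\begin{equation}\label{eq:XmodI}
X_r/I=\Phi^nM_r .
\end{equation}
\end{cons}

\begin{prop}\label{prop:small}
The spectrum $X_r$ is $D$-bounded by $K^{C-r}b(K)^n$ for all $r>n$, with $C$ independent of $r$.
\end{prop}

\begin{proof}
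Let $U$ be attached to $(n+1,0)$. The classes $\tau$ and $2$ act trivially on $X_r$, and $v_1,v_2,\ldots$ act regularly. So $U\wedge X_r$ is an extension of four shifts of the comodule $U\otimes\Phi^nM_r$, and $U\wedge Z_d\wedge X_r$ is an extension of finitely many.

The homotopy of $U\otimes\Phi^nM_r$ is the cohomology of $\Phi^nM_r$ over the exterior algebra $\Lambda$ dual to $P/\!/U$. Write $\Lambda=\Lambda'\otimes\Lambda''$, where $\Lambda'$ is generated by the duals of $t_i^{2^n}$ for $n+1<i\leq r+1$. These act on $\Phi^nM_r$ as the Milnor primitives $Q_{i-1}\in A(r)$ act on $M_r$. So $\Phi^nM_r$ is free over $\Lambda'$, and its cohomology is that of a finite $\Lambda''$-module. It is therefore bounded by finitely many shifts of the ring \eqref{eq:piU} with $r-n$ generators omitted. Remark \ref{rem:count} and \eqref{eq:bandU} give
\[
|H_d(Z_d\wedge X_r)|_K=O\big(K^{C-r}b(K)^n\big)
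\]
with $C$ independent of $r$.

For every other $d'\in\mathcal D$ with $d'\leq D$, Proposition \ref{prop:band} bounds $|H_{d'}(Z_{d'}\wedge X_r)|_K$ by $b(K)^{n-1}K^{O(1)}$, which is smaller. Apply Lemma \ref{lem:sector} to the self-maps $y_{d'}\wedge X_r$, by downward induction on $d'$. The number of steps and the exponent lost at each step do not depend on $r$. This proves the bound for $Z_1\wedge X_r=X_r/2$, of which $X_r$ is a retract.
\end{proof}

\subsection{Generating the sphere}\label{ss:generate}

\begin{prop}\label{prop:generate}
For every $r$, the thick subcategory generated by $X_r$, $F_r$ and $Z_d$ contains $S$.
\end{prop}

\begin{proof}
Let $R$ be the finite localization of $S$ away from these three spectra. It is an $E_\infty$ ring whose smash product with each of them is zero, and we must show that $R=0$. Say that $R$ \emph{kills} $W$ if $R\wedge W=0$. Since $S$ is compact, if $R$ kills a sequential colimit of rings then it kills one of the terms. Two steps of the argument are deferred to Lemmas \ref{lem:adjoin} and \ref{lem:height}.

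\emph{Step 1: $R$ kills $T=T(n,0)$.} By the cobar complex of $\F_2[t_{n+1},t_{n+2},\ldots]$, the ring $T$ has a $d$-line. So does its smash product with any finite spectrum. Hence $y_{d'}$ is nilpotent on $T\wedge Z_{d'}$ for $d'<d$, and $2$ is zero on $T$. Thus $T$ lies in the thick subcategory generated by $T\wedge Z_d$.

\emph{Step 2: $R$ kills $BP_*/I$.} Suppose that $R$ kills $T(a,j)$, where $j<a\leq n$. Then $x=h_{a,j}$ is invertible in $R\wedge T(a,j+1)$. Let $U$ be attached to $(a,j)$. The comodule $X_r/I$ is built from $X_r$, and $U\otimes X_r/I$ is filtered by shifts of it, so $R$ kills $U\otimes X_r/I$. Since $a\leq n$, the algebra $U$ contains all $2^n$th powers in $P$. By \eqref{eq:XmodI}, $P/\!/U$ coacts trivially on $X_r/I$, so $U\otimes X_r/I$ is a non-empty sum of shifts of $U$. Hence $R$ kills $U$, and therefore some $U_i$.

By Lemma \ref{lem:rel}(3) and Lemma \ref{lem:adjoin}, we may lower $i$ one step at a time, and $R$ kills $U_{a+1}=T(a,j+1)$. By induction on $j$, if $R$ kills $T(a,0)$ then it kills $T(a,a)$. By Lemma \ref{lem:rel}(1) and Lemma \ref{lem:adjoin} it then kills $T(a,\infty)$, which is $T(a-1,0)$ when $a>1$. Starting from Step 1 and descending on $a$, we reach $T(1,\infty)=BP_*/I$.

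\emph{Step 3: $R=0$.} By Step 2, $R$ kills $BP_*/I_m$ for some finite $m$. By Lemma \ref{lem:height} and downward induction, it kills $BP_*/2=\Ct/2$. Since $R$ kills $F_r$, Lemma \ref{lem:F} shows that $2$ is nilpotent in $R$. So $R$ kills $\Ct$, and $\tau$ is invertible in $R$. Thus $R$ corresponds to a $2$-local classical spectrum whose smash product with a rationally non-trivial finite complex is zero. It is zero by the thick subcategory theorem \cite{HS}.
\end{proof}

\begin{lemma}\label{lem:adjoin}
Let $O\subset O[u]$ be one of the inclusions $T(a,\infty)\subset T(a,a)$ or $U_i\subset U_{i+1}$, and let $z_c\in\piss O$ be the class of $u^{2^c}$. Let $R$ be an $E_\infty$ ring such that each $z_c$ is nilpotent in $\piss(R\wedge O)$. If $R$ kills $O[u]$, then it kills $O$.
\end{lemma}

\begin{proof}
Consider the Hopf algebra $\F_2[u]$ with $u$ primitive, regraded so that $|u|=1$. Let $V_c$ be the subcomodule spanned by $1,u,\ldots,u^{2^c-1}$. Inflation to $P/\!/O$ followed by coinduction to $P$ is an exact symmetric monoidal functor from finite complexes of $\F_2[u]$-comodules to $O$-modules. It takes $V_c$ to $O/(z_0,\ldots,z_{c-1})$, and the colimit of these modules is $O[u]$.

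So the unit of $R\wedge O$ vanishes in $R\wedge O/(z_0,\ldots,z_{c-1})$ for some $c$. Let $\theta\colon\Sigma^{-1}(V_c/\F_2)\to\F_2$ be the fiber of $\F_2\to V_c$. Over $R\wedge O$, the map $\theta$ and all its tensor powers become split epimorphisms.

On the other hand $\theta^{\otimes l}\otimes V_c$ is an element of $\Ext^l\big((V_c/\F_2)^{\otimes l}\otimes V_c,\,V_c\big)$ of internal degree zero. The first argument is concentrated in degrees at most $(l+1)(2^c-1)$. Since $\Ext(\F_2,V_c)=\F_2[z_c,z_{c+1},\ldots]$, the group $\Ext^l(\F_2,V_c)$ is concentrated in degrees at least $l\,2^c$. So $\theta^{\otimes l}\otimes V_c=0$ for $l=2^c$. It follows that $R$ kills $O/(z_0,\ldots,z_{c-1})$. As these classes are nilpotent in $R\wedge O$, it kills $O$.
\end{proof}

The next lemma is the reason for using quaternionic projective spaces.

\begin{lemma}\label{lem:height}
Let $m\geq1$. If $R$ kills $X_r$ and $BP_*/I_{m+1}$, then it kills $BP_*/I_m$.
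\end{lemma}

\begin{proof}
Put $B=BP_*/I_m$, so that $v_m$ is invertible on $R\wedge B$. Consider the extension of comodules, all finite free over $B$,
\[
0\to B\to\End_B(X_r/I_m)\to Q\to0,
\]
and its boundary map $\psi\colon\Sigma^{-1}Q\to B$. Each $\End_B(X_r/I_m)\otimes_BQ^{\otimes i}$ is filtered by shifts of $X_r/I_m$, so it is killed by $R$. Hence every tensor power $\psi^{\otimes l}$ over $B$ becomes an equivalence after smashing with $R$. It suffices to show that
\[
\psi^{\otimes l}\in\Ext^l_\Gamma\big(BP_*,\operatorname{Hom}_B(Q,B)^{\otimes l}\big)
\]
is killed by a power of $v_m$ for some $l$.

Let $S_m$ be the group of strict automorphisms of the Honda formal group law of height $m$ over $\F_{2^m}$. For a comodule $E$ that is finite free over $B$, Morava's change of rings theorem \cite[Sections 6.1 and 6.2]{Rav86} embeds $v_m^{-1}\Ext_\Gamma(BP_*,E)$, degree by degree, in the continuous cohomology $H^*(S_m;\F_{2^m}\otimes_BE)$. The embedding respects tensor products. For a profinite group, a map of bounded complexes of finite-dimensional discrete representations in characteristic $2$ is tensor-nilpotent if its restriction to every finite elementary abelian $2$-subgroup is zero \cite[Section 4.D]{BG}. Since $S_m$ lies in a division algebra, its only element of order $2$ is $-1$.

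Now $BP^*\mathbb HP^\infty$ is the subring of $BP^*\C P^\infty=BP^*[[t]]$ topologically generated by $t\cdot[-1](t)$, and this element is fixed by $t\mapsto[-1](t)$. So $-1\in S_m$ acts trivially on the representation attached to $\mathbb HP^N$. Tensor powers, summands and Frobenius twists inherit this property. The extension above thus splits over $\{\pm1\}$, and the restriction of $\psi$ is zero.
\end{proof}

\subsection{The construction of the families}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{thm:most}]
Call a bigraded group \emph{negligible} if its function $\ell_D$ is $O(K^{-A}\ell_D(\piss S;K))$ after discarding finitely many degrees. By Proposition \ref{prop:small}, Lemma \ref{lem:F} and the lower bound in Theorem \ref{thm:size}, we can choose $r$ so that every object in the thick subcategory $\mathcal N$ generated by $X=X_r\vee F_r$ has negligible homotopy.

\emph{Step 1: the complex $Y$.} Let $\phi\colon G\to S$ and $\phi'\colon G'\to S$ be the fibers of the units $S\to Z_d\wedge Z_d^\vee$ and $S\to X\wedge X^\vee$. Then $\phi\wedge Z_d=0$ and $\phi'\wedge X=0$. The finite spectra $W$ such that $(\phi\wedge\phi')^{\wedge l}\wedge W=0$ for some $l$ form a thick subcategory. By Proposition \ref{prop:generate} it contains $S$. So we may fix $l$ with $\phi^{\wedge l}\wedge(\phi')^{\wedge l}=0$. It follows that $\phi^{\wedge l}$ factors through the smash product of $G^{\wedge l}$ with the cofiber of $(\phi')^{\wedge l}$, which is an object of $\mathcal N$.

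Let $\iota\colon S\to Y'$ be the cofiber of $\phi^{\wedge l}$, and let $p\colon Y\to S$ be the dual of $\iota$. The kernel of $\iota_*$ is the image of $\phi^{\wedge l}$ on homotopy, and the cokernel of $p_*$ is the image of its dual. Both are therefore negligible.

\emph{Step 2: the subgroup $N$.} The spectra $Y$ and $Y'$ lie in the thick subcategory generated by $Z_d$, so they are torsion and have $d$-lines. Choose self-maps $y$ and $y'$ by Proposition \ref{prop:selfmap}. Passing to powers, we may assume that they have the same degree. Let $M$ be the image of $p_*$, and let $N$ be the kernel of
\[
M\xrightarrow{\ \iota_*\ }\piss Y'\longrightarrow(y')^{-1}\piss Y'.
\]
The spectrum $Y'/y'$ has a $d^+$-line, so by Proposition \ref{prop:sector} it is $D$-bounded by $K^Cb(K)^{n-1}$. By Lemma \ref{lem:sector}(2), the $y'$-power torsion in $\piss Y'$ is negligible. So $N$ and $\piss S/M$ are negligible. Their groups in the sector are finite, so this proves (2).

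\emph{Step 3: non-vanishing.} Let $L=(y')^{-1}\piss(Y^\vee\wedge Y')$. By Proposition \ref{prop:band}, $L$ is finite in each degree. The spectrum $(Y/y)^\vee\wedge Y'$ has a $d^+$-line, so its homotopy is $y'$-power torsion. Hence precomposition with $y$ is bijective on $L$, and $g\mapsto(y')^{-1}gy$ is a permutation of the finite set $L_{0,0}$. After replacing $y$ and $y'$ by a common power, which does not change $N$, this permutation is the identity. Taking $g=\iota p$, we get
\[
\iota\,p\,y^k\xi=(y')^k\,\iota\,p\,\xi\quad\text{in }(y')^{-1}\piss Y'
\]
for all $\xi$ and $k$. If $p\xi\notin N$, the right-hand side is non-zero. This proves (1).

\emph{Step 4: a power of $y$ is a $w_n$-self-map.} The comodule $P$ is the spectrum $H\F_2\wedge\Ct$. The kernel of the Milnor primitive $Q_m$ on $P$ has the resolution $P\to P\to\cdots$ in which each map is $Q_m$. This resolution gives the tower that characterizes the connective theory $k(w_m)$ in \cite[Section 3.1]{Ghe}. So $k(w_m)$ is a $P$-comodule in non-negative weights, and smashing with it preserves vanishing lines. It follows that $K(w_m)_{*,*}W=0$ whenever $W$ has a $d'$-line with $d'>2^{m+1}-1$. Thus $K(w_m)_{*,*}Y=0$ for $m<n$, and $y$ is a $K(w_n)$-equivalence.

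The $K(w_n)$-homology of a finite spectrum has finite rank, so it occupies finitely many values of $\delta_d$. Hence $y_{d'}$ acts nilpotently on $K(w_n)_{*,*}Z_{d'}$ for $d'<d$. Starting from $K(w_n)_{*,*}(S/2)\neq0$, we get $K(w_n)_{*,*}Z_d\neq0$. Since $K(w_n)$ is a field, $\phi$ is then zero in $K(w_n)$-homology, so $Y'$ and $Y$ have non-zero $K(w_n)$-homology. Finally, if $y$ has filtration $f$, then $w_n^{-f}y$ is a degree-preserving automorphism of a finitely generated $\F_2[w_n^{\pm1}]$-module. It has finite order, so a power of $y$ acts as a power of $w_n$. Replacing $y$ by this power preserves (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Apply Theorem \ref{thm:most} with any admissible $D$ and with $A=1$. By part (2) and Theorem \ref{thm:size}, we have $M\neq N$. Any $\xi$ with $p\xi\notin N$ gives the required family.
\end{proof}

\begin{remark}[The number of families]
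The quotient $M/N$ embeds in $(y')^{-1}\piss Y'$ and has length $b(K)^nK^{O(1)}$ in the sector through weight $K$. A single family has $O(K)$ members there. So for $n\geq1$ the number of distinct $w_n$-periodic families that have appeared by weight $K$ grows faster than any polynomial. In particular, no finitely generated ring can describe the $w_n$-periodic stems in the way that the ring of Andrews and Miller describes the $\eta$-periodic ones.
\end{remark}

\end{document}
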